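\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cat}{\operatorname{CAT}}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Quasiflats in injective spaces and Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
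We prove that in an injective metric space every quasiflat of top rank, and more generally every Morse quasiflat, is at finite Hausdorff distance from a finite union of $\ell_\infty$ Weyl sectors. This applies to all Helly groups, including Garside groups and Artin groups of type FC. The same method shows that Morse quasiflats in Davis complexes are finite unions of flat orthants, and that quasi-isometries between Coxeter groups preserve Morse flats, as conjectured by Huang, Kleiner and Stadler.
\end{abstract}

\section{Introduction}

Proofs of quasi-isometric rigidity in higher rank tend to start from a theorem that cuts each quasiflat into finitely many standard pieces. Such theorems are known for symmetric spaces and Euclidean buildings \cite{klle,ef}, for $\cat(0)$ $2$-complexes \cite{bks}, cube complexes \cite{huang} and $2$-dimensional Artin groups \cite{ho2}, and for quasiflats of top rank in hierarchically hyperbolic and coarse median spaces \cite{bhs,bow}. When only a convexity property of the space is assumed, the available results give sublinear closeness to a cone \cite{klla,hks2}. We obtain finitely many flat pieces, with bounded error, in every injective metric space. No assumption is made on dimension, local compactness or symmetry.

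Let $\Delta^n=\{t_1\geq\dots\geq t_n\geq0\}\subset\ell_\infty^n$. An \emph{$n$-sector} is the image of $\Delta^n$ under a map that preserves distances up to a bounded additive error.

\begin{theorem}\label{main}
Let $Q$ be an $n$-quasiflat in an injective metric space $X$. Suppose that $X$ has asymptotic rank $n$, or more generally that $Q$ is Morse. Then $Q$ is at finite Hausdorff distance from a finite union of $n$-sectors, whose number is bounded in terms of $n$ and the multiplicative constant of $Q$. If $X$ is proper, the sectors can be chosen isometric to $\Delta^n$.
\end{theorem}

The Morse condition, due to Huang, Kleiner and Stadler \cite{hks1,hks2}, is recalled in Definition \ref{defmorse}. Theorem \ref{injprecise} is a sharper statement. It determines the metric on all of $Q$ up to an additive constant, has uniform bounds, and controls coarse intersections.

Every Helly group acts geometrically on a proper injective space \cite{lang,helly}, whose asymptotic rank is the largest dimension of a quasiflat \cite[Corollary 1.5]{jl}. So Theorem \ref{main} gives a quasiflat theorem for Garside groups and for Artin groups of spherical and FC type in all dimensions \cite{ho1}; the FC case was raised in \cite[\S1.5]{hks2}. It applies to Morse quasiflats of every dimension in mapping class groups and other hierarchically hyperbolic spaces, since these are quasi-isometric to injective spaces \cite{hhp}. It also covers $n$-quasiflats in any metric space that is $(n,\delta)$-hyperbolic in the sense of J\o rgensen and Lang, since the injective hull of such a space has asymptotic rank at most $n$ \cite[Theorem 1.2]{jl}.

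The method also works for a class of $\cat(0)$ complexes. The next two theorems prove the two assertions of the conjecture in \cite[\S1.5]{hks2}. They apply in particular to quasiflats and flats of maximal dimension, which may be much smaller than the dimension of the complex.

\begin{theorem}\label{coxmain}
In the Davis complex of a finitely generated Coxeter group, every Morse $n$-quasiflat is at finite Hausdorff distance from a finite union of pairwise disjoint flat $n$-orthants.
\end{theorem}

\begin{theorem}\label{coxflats}
An $(L,A)$-quasi-isometry between two such Davis complexes maps each Morse flat to within finite Hausdorff distance of a flat. The distance is bounded, for given complexes and given $L,A$, as the flat ranges over a uniformly Morse family, for instance over all flats of maximal dimension.
\end{theorem}

Bestvina, Kleiner and Sageev \cite{bks} replace a quasiflat by the support of a homology class, which requires the quasiflat to have the dimension of the ambient complex. Our plan is to trap the quasiflat in a polyhedron first. A large ball in $Q$ contains a coarse net whose size does not depend on the radius. The injective hull of this net is a polyhedron of bounded complexity, and it is a retract of $X$. An induction on scales shows that half of the ball lies at bounded distance from it. Local homology then forces $Q$ into the $n$-skeleton of the polyhedron, and a degree argument shows that $Q$ is close to a union of whole $n$-cells.

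\bigskip
{\bf Remarks.}
\begin{enumerate}
\item Hulls of boundedly many points were used to study quasiflats in \cite{bhs,bow}, and inductions on scales in \cite{klla,hks2}. The arguments of \cite{bhs,bow} need a coarse median, which some Helly groups, such as uniform lattices in $\tilde C_2$-buildings, do not have \cite{hae}. We do not identify our sectors with the standard orthants of \cite{bhs}.

\item Theorem \ref{coxmain} was proved for cube complexes, and Theorem \ref{coxflats} for special cube complexes, in \cite{bks,raag,huang,hks2}. The counting of minimal pieces in Section \ref{secflats} is modelled on \cite[\S5]{huang}. Our main input from the theory of Coxeter groups is the Grid Lemma of Caprace and Przytycki \cite{cm}. Genuine flats in Davis complexes were analyzed in \cite{ch}.

\item We do not settle whether a quasiflat of top rank in an arbitrary cocompact $\cat(0)$ space is close to finitely many flat cones.
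\end{enumerate}

\tableofcontents

\section{Preliminaries}

\subsection{Morse quasiflats}
Throughout, $n\geq1$. We write $B(u,r)$ and $S(u,r)$ for closed balls and spheres in $\R^n$, and $N_r(Y)$ for closed neighborhoods. An \emph{$(L,A)$-quasiflat} is a map $f:\R^n\to X$ with
$$L^{-1}|u-v|-A\leq d(f(u),f(v))\leq L|u-v|+A,$$
or the image $Q$ of such a map.

The space $X$ will always be injective or complete $\cat(0)$. In both cases there is a choice of geodesics $c_{xy}:[0,1]\to X$ with
$$d(c_{xy}(t),c_{x'y'}(t))\leq(1-t)d(x,x')+t\,d(y,y');$$
see \cite[Proposition 3.8]{lang}. This structure passes to asymptotic cones. Hence the cones are contractible, and any two maps into a cone are homotopic along geodesics.

Let $\Q$ be a family of $n$-dimensional $(L,A)$-quasiflats. Choose $f_k\in\Q$, points $u_k\in\R^n$, scales $r_k\to\infty$, and a nonprincipal ultrafilter $\om$. Let $X_\om$ be the ultralimit of $(X,d/r_k)$ with base points $f_k(u_k)$. The maps $v\mapsto f_k(u_k+r_kv)$ converge to an $L$-bilipschitz embedding $f_\om:\R^n\to X_\om$, which we call a \emph{limit} of $\Q$.

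\begin{definition}\label{defmorse}
The family $\Q$ is \emph{uniformly Morse} if every limit induces an injection
$$H_n(\R^n,\R^n\sm\{0\})\longrightarrow H_n(X_\om,X_\om\sm\{f_\om(0)\}).$$
A quasiflat $f$ is \emph{Morse} if the family $\{f\}$ is uniformly Morse.
\end{definition}

For one quasiflat this is the definition in \cite{hks2}, and fixing a uniformly Morse family plays the role of fixing the ``Morse data'' there. Since base points can be moved, the condition says that for each ball $B\subset\R^n$ and each interior point $v$, the cycle $f_\om|_{\partial B}$ has infinite order in $\tilde H_{n-1}(X_\om\sm\{f_\om(v)\})$. The images of a uniformly Morse family under all quasi-isometries $X\to X'$ with given constants again form a uniformly Morse family.

The \emph{asymptotic rank} of $X$ is the supremum of the integers $m$ such that some asymptotic cone contains a ball of an $m$-dimensional normed space.

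\subsection{Root arrangements}
The \emph{roots} on $\ell_\infty^N$ are the linear forms $x_i$ and $x_i\pm x_j$, $i<j$. A \emph{root arrangement} $\A$ is a set of hyperplanes $\{\alpha=b_\alpha\}$, with at most one for each root $\alpha$. A \emph{face} is the closure of a nonempty set obtained by prescribing the sign ($+$, $-$ or $0$) of every $\alpha-b_\alpha$. A \emph{subcomplex} is a union of faces. A \emph{$k$-plane} is an intersection of $N-k$ hyperplanes of $\A$ with independent normals. The union $\A^{(k)}$ of the $k$-planes is also the union of the faces of dimension at most $k$.

The \emph{Weyl fan} is the arrangement of all the hyperplanes $\{\alpha=0\}$. After a signed permutation of coordinates, each of its $n$-faces has the form
$$x_1=\dots=x_{k_1}\geq x_{k_1+1}=\dots=x_{k_2}\geq\dots\geq x_{k_n}\geq0,\qquad x_i=0\ \ (i>k_n),$$
so it is isometric to $\Delta^n$. Every $n$-plane of a root arrangement is a translate of an $n$-plane of the Weyl fan, and hence is isometric to $\ell_\infty^n$.

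We will use \emph{Hoffman's bound} \cite{hof}. If a finite system of weak linear inequalities is solvable, then the distance from a point to the solution set is at most $C$ times the largest violation of an inequality at that point. Here $C$ depends on the linear forms but not on the constant terms.

For subsets $P_k\subset\ell_\infty^N$, let $\lim_\om P_k$ be the set of ultralimits of bounded sequences $x_k\in P_k$.

\begin{lemma}\label{limits}
Let $P_k$ be a subcomplex of a root arrangement $\A_k$ in $\ell_\infty^N$. Let $\A_\om$ consist of the nonempty limits of the hyperplanes of $\A_k$, taken root by root. Then $\lim_\om P_k$ is a subcomplex of $\A_\om$, and $\lim_\om\A_k^{(n)}=\A_\om^{(n)}$.
\end{lemma}

\begin{proof}
There are finitely many sign patterns, so it suffices to consider a sequence of faces with one pattern and with nonempty limit. The constraints whose constant terms diverge are then vacuous on bounded sets. By Hoffman's bound, the limit is the solution set of the limits of the remaining constraints, which is a subcomplex of $\A_\om$. The same argument applies to systems of $N-n$ independent equations, which are always solvable. This gives the second assertion.
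\end{proof}

\subsection{Injective hulls}\label{sechull}
A metric space is \emph{injective} if every partially defined $1$-Lipschitz map into it has a $1$-Lipschitz extension. For a finite metric space $Z=\{z_1,\dots,z_N\}$ put
$$E(Z)=\{x\in\ell_\infty^N\mid x_i=\max_j\,(d(z_i,z_j)-x_j)\text{ for all }i\}.$$
This is a compact injective space, and it contains $Z$ by way of $z\mapsto(d(z,z_i))_i$. If $Z$ lies in an injective space $X$, the inclusion extends to an isometric embedding $\iota:E(Z)\to X$ \cite{isbell,dress,lang}. By injectivity of $E(Z)$ there is a $1$-Lipschitz map $\pi:X\to E(Z)$ with $\pi\iota=\mathrm{id}$.

Membership in $E(Z)$ depends only on the signs of the numbers $x_i+x_j-d(z_i,z_j)$, $i\leq j$. So $E(Z)$ is a subcomplex of a root arrangement $\A_Z$.

\section{Retracts and skeleta}

Propositions \ref{trap}, \ref{skeleton} and \ref{fill} carry out the three steps described in the introduction. At the end of the section we check that top rank implies the Morse condition. Until then, $\Q$ is a uniformly Morse family of $n$-dimensional $(L,A)$-quasiflats in $X$.

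\subsection{Trapping a quasiflat in a retract}
For $\la\geq1$, call $Y\subset X$ a \emph{$\la$-retract} if there is a map $\pi:X\to Y$ such that $d(\pi x,\pi x')\leq\la\,d(x,x')+\la$ on $X$ and $d(\pi y,y)\leq\la$ on $Y$. Injective subspaces, and closed convex subsets of $\cat(0)$ spaces, are $1$-retracts.

\begin{proposition}\label{trap}
Let $\eps=1/(2L(\la+1))$. There is $D=D(\Q,\la)$ such that for every $f\in\Q$, every $\la$-retract $Y$ and every $R>0$,
$$f(B(0,R))\subset N_{\eps R/4}(Y)\quad\Longrightarrow\quad f(B(0,R/2))\subset N_D(Y).$$
\end{proposition}

It is essential that $\eps$ is a fixed number. It allows the hypothesis to be met by the hull of boundedly many points.

\begin{proof}
We claim that there is $r_*$ such that, whenever $r\geq r_*$ and $f(S(u,r))\subset N_{\eps r}(Y)$, we have $d(f(u),Y)\leq\eps r/2$.

If not, a sequence of counterexamples yields a limit $f_\om$ and a $\la$-Lipschitz retraction $\pi_\om:X_\om\to Y_\om$. Here $q=f_\om(0)$ is not in $Y_\om$, while the image of $S=S(0,1)$ lies within $\eps$ of $Y_\om$. So $\pi_\om$ moves the points of $f_\om(S)$ by at most $(\la+1)\eps=1/(2L)$. These points are at distance at least $1/L$ from $q$. Therefore $f_\om|_S$ is homotopic to $\pi_\om f_\om|_S$ in $X_\om\sm\{q\}$. The latter extends over the ball inside $Y_\om\subset X_\om\sm\{q\}$. This contradicts the Morse condition and proves the claim.

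Put $r_j=2^{-j-2}R$, $R_0=R$ and $R_{j+1}=R_j-r_j$, so that $R_j\geq R/2$. If $f(B(0,R_j))\subset N_{\eps r_j}(Y)$ and $r_j\geq r_*$, the claim gives $f(B(0,R_{j+1}))\subset N_{\eps r_{j+1}}(Y)$. Stopping at the first $j$ with $r_j<r_*$, we get the result with $D=\eps r_*$.
\end{proof}

\subsection{Passing to the skeleton}

\begin{proposition}\label{skeleton}
Given $N,\la,D$, there is $D'$ with the following property. Let $P$ be a subcomplex of a root arrangement $\A$ in $\ell_\infty^N$, and let $\iota:P\to X$ be a $(\la,\la)$-quasi-isometric embedding. Suppose $f\in\Q$ and $f(B(u,D'))\subset N_D(\iota(P))$. Then every $y\in P$ with $d(\iota(y),f(u))\leq D$ lies within $D'$ of $\A^{(n)}$.
\end{proposition}

\begin{proof}
Take counterexamples with $D'=k$, translate so that $y=0$, and rescale by $1/k$. By Lemma \ref{limits} we obtain a subcomplex $P_\om$ of a root arrangement $\A_\om$, with $0\in P_\om\sm\A_\om^{(n)}$. We also obtain a bilipschitz embedding $\iota_\om:P_\om\to X_\om$ whose image contains $f_\om(B(0,1))$, with $\iota_\om(0)=f_\om(0)$. Thus the map in Definition \ref{defmorse} factors through $H_n(P_\om,P_\om\sm\{0\})$.

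The smallest face containing $0$ has dimension $m>n$. Near $0$, the set $P_\om$ is the product of $\R^m$ with another space. By the K\"unneth formula its local homology at $0$ vanishes in degrees less than $m$. This is a contradiction.
\end{proof}

\subsection{Quasiflats near a skeleton}
The third step takes place in $\ell_\infty^N$ and does not use the Morse condition.

\begin{proposition}\label{fill}
Given $N,L,A,D$, there is $D'$ with the following property. Let $\A$ be a root arrangement in $\ell_\infty^N$, and let $F:\R^n\to\ell_\infty^N$ be an $(L,A)$-quasiflat with image in $N_D(\A^{(n)})$. Then $F(\R^n)$ is within Hausdorff distance $D'$ of a union of $n$-faces of $\A$.
\end{proposition}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $N,L,A,D$. The number of planes of $\A$ is bounded. Extending from a net one coordinate at a time, and changing the constants, we may assume that $F$ is $L$-Lipschitz.

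Fix an $n$-plane $V$. Let $p_V$ be the Euclidean orthogonal projection to $V$, so that $\|x-p_Vx\|\leq\sqrt N\,d(x,V)$. Call a hyperplane of $\A$ \emph{transverse} if it is not parallel to $V$. The function $d(\cdot,V)$ is constant on each $n$-plane parallel to $V$. So there is a bounded number $s>D$ which is not a value of this function on the $D$-neighborhood of any such plane. Every other $n$-plane lies in a transverse hyperplane. Consequently
\begin{equation}\label{gap}
d(F(u),V)\neq s\quad\text{if }d(F(u),H)>D\text{ for all transverse }H.
\end{equation}
Put $G_V=\{p_VF(u)\mid d(F(u),V)<s\}$. For an $n$-face $\tau\subset V$, let $\tau_t$ be the convex set of points of $\tau$ at distance at least $t$ from all transverse hyperplanes. Let $\rho=L(A+2\sqrt Ns+2)$, and fix a bounded $t$, the same for all $V$, with $t>L\rho+\sqrt Ns+D$.

We claim that if $G_V$ meets $\tau_t$, then it contains $\tau_t$. Suppose that $y=p_VF(u)\in\tau_t$ and $d(F(u),V)<s$. On $B(u,\rho)$ the map $F$ stays more than $D$ away from the transverse hyperplanes. By (\ref{gap}) and connectedness, $d(F,V)<s$ on this ball. So $\phi=p_VF$ maps the ball into $G_V$, and sends points at distance at least $\rho$ to points at distance at least $2$.

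For $|v|=\rho$ and $0\leq\theta\leq1$, the vector $\phi(u+v)-\phi(u-\theta v)$ is therefore nonzero. For $\theta=1$ it is an odd function of $v$, and so has odd degree by Borsuk's theorem. Taking $\theta=0$, we see that $\phi|_{S(u,\rho)}$ has nonzero degree about $y$ in $V$, and stays at distance at least $2$ from $y$. Hence $G_V$ contains the unit ball about $y$ in $V$. Since $\tau_t$ is connected, the claim follows.

Let $K$ be the union, over all $V$, of the $n$-faces $\tau\subset V$ for which $\tau_t$ meets $G_V$. By Hoffman's bound each such $\tau$ lies in a bounded neighborhood of $\tau_t$. So $K$ lies in a bounded neighborhood of $F(\R^n)$.

For the converse, fix a constant $t'$. A ball of large radius $r$ in $\R^n$ contains at least $cr^n$ points with $1$-separated images. These images lie in a ball of radius $Lr$, so at most $C(t')r^{n-1}$ of them are within $t'$ of $\A^{(n-1)}$. Thus every point of $\R^n$ is at bounded distance from a point $u$ with $d(F(u),\A^{(n-1)})>t'$. Choose an $n$-plane $V$ within $D$ of $F(u)$, and let $y=p_VF(u)\in G_V$. If $H$ is transverse, then $H\cap V$ is an $(n-1)$-plane, and
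$$d(y,H)\geq c'\,d(y,H\cap V)\geq c'(t'-\sqrt ND),$$
where $c'>0$ depends only on $N$. For suitable bounded $t'$ this exceeds $t$, and then $y\in K$.
\end{proof}

\subsection{Quasiflats of top rank}
The $\cat(0)$ case of the next lemma is known; compare \cite{hks1}.

\begin{lemma}\label{toprank}
Let $X$ be an injective space of asymptotic rank at most $n$, or a proper cocompact $\cat(0)$ space with no $(n+1)$-flat. Then for all $L,A$, the $n$-dimensional $(L,A)$-quasiflats in $X$ form a uniformly Morse family.
\end{lemma}

\begin{proof}
Let $f_\om$ be a limit, $q=f_\om(0)$, $B=B(0,1)$ and $S=\partial B$. Suppose that $m\,f_\om|_S=\partial c$, where $m\neq0$ and $c$ is a singular chain missing $q$. Choose $\delta>0$ so that $c$ and $f_\om(S)$ stay at distance at least $\delta$ from $q$, and let $\eta>0$ be much smaller than $\delta$.

We first find a $1$-Lipschitz retraction $\pi:X_\om\to P$ which moves the points of $c$ and of $f_\om(B)$ by at most $2\eta$, and such that $H_{n+1}(P,U)=0$ for all open $U\subset P$. In the $\cat(0)$ case we take $P=X_\om$, by \cite[Theorems A and C]{kle}. In the injective case, choose a finite $\eta$-net in the compact set in question, and represent it by finite sets $Z_k\subset X$. Let $P$ be the limit of the rescaled hulls $E(Z_k)$. It is a $1$-Lipschitz retract of $X_\om$ containing the net. By Lemma \ref{limits} it is isometric to a compact polyhedron in some $\ell_\infty^N$, and its dimension is at most $n$ by the rank assumption.

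Since $P$ is contractible, $H_n(U)=0$ for all open $U\subset P$. Let
$$U_1=\{x\in P\mid d(x,f_\om(B))<3\eta\},\qquad U_2=\{x\in P\mid d(x,q)>\delta/2\}.$$
The cycle $z=m\,\pi f_\om|_S$ bounds in $U_1$ and in $U_2$. As $H_n(U_1\cup U_2)=0$, the Mayer--Vietoris sequence shows that $z$ bounds in $U_1\cap U_2$.

Extend $f_\om^{-1}$ to an $L\sqrt n$-Lipschitz map $g:X_\om\to\R^n$. For small $\eta$, the set $g(U_1\cap U_2)$ misses $0$, and $g\pi f_\om|_S$ is close to the identity. So $g(z)$ has degree $m$ about $0$ and bounds in $\R^n\sm\{0\}$, which is impossible.
\end{proof}

\section{Quasiflats in injective spaces}

Here $X$ denotes an injective space, and $\Q$ a uniformly Morse family of $n$-dimensional $(L,A)$-quasiflats in $X$.

\begin{theorem}\label{injprecise}
Let $k\geq1$ and $N=k\lceil(65L^2)^n\rceil$. There is $D=D(\Q,k)$ such that for any $Q_1,\dots,Q_k\in\Q$ there are a $1$-Lipschitz map $\Phi:X\to\ell_\infty^N$ and a root arrangement $\A$ with the following properties.

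1. $\|\Phi(x)-\Phi(y)\|\geq d(x,y)-D$ for all $x,y\in Q_1\cup\dots\cup Q_k$.

2. Each $\Phi(Q_i)$ is within Hausdorff distance $D$ of a union of $n$-faces of $\A$.

3. Each $\Phi(Q_i)$ is at finite Hausdorff distance from a union $K_i$ of $n$-faces of the Weyl fan.
\end{theorem}

\begin{proof}
Let $f_i$ parametrize $Q_i$, and let $R$ be a large integer. A maximal $R/(32L^2)$-separated subset of $B(0,R)$ has at most $(65L^2)^n$ points. Take its images under $f_1,\dots,f_k$, and add points if necessary, to get a set $Z_R\subset X$ with exactly $N$ elements. Once $R\geq32LA$, each $f_i(B(0,R))$ lies within $R/(16L)$ of $Z_R$.

Let $\iota_R:E(Z_R)\to X$ and $\pi_R:X\to E(Z_R)$ be as in \S\ref{sechull}. Proposition \ref{trap}, with $\la=1$, gives a constant $D_1$ independent of $R$ such that $f_i(B(0,R/2))$ lies within $D_1$ of the image of $\iota_R$. Hence
\begin{equation}\label{almostid}
d(\iota_R\pi_R(x),x)\leq2D_1\qquad\text{for }x\in f_i(B(0,R/2)).
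\end{equation}
By Proposition \ref{skeleton} there is $D_2$ such that, for large $R$, the set $\pi_Rf_i(B(0,R/4))$ lies within $D_2$ of $\A_{Z_R}^{(n)}$.

Translate the hulls and their arrangements in $\ell_\infty^N$ so that $\pi_Rf_1(0)=0$. Now let $R\to\infty$ along an ultrafilter, without rescaling. The maps $\pi_R$ converge pointwise to a $1$-Lipschitz map $\Phi$, and the arrangements converge to a root arrangement $\A$. By (\ref{almostid}), assertion 1 holds with the constant $4D_1$. By Lemma \ref{limits}, $\Phi(Q_i)\subset N_{D_2}(\A^{(n)})$. Proposition \ref{fill}, applied to $\Phi f_i$, gives assertion 2.

Finally, $\A^{(n)}$ lies in a finite neighborhood of the $n$-skeleton of the Weyl fan. A second application of Proposition \ref{fill} gives assertion 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{toprank} we may assume that $Q$ is Morse. Apply Theorem \ref{injprecise} with $k=1$. A coarse inverse of $\Phi|_Q$ sends each $n$-face of $K_1$ to a sector, and the number of these faces is bounded in terms of $N$.

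Suppose that $X$ is proper. The translated hulls converge to a subcomplex $P$ of $\A$ containing $\Phi(X)$. The maps $\iota_R$ converge to an isometric embedding $\iota:P\to X$, and $d(\iota\Phi(x),x)\leq2D_1$ on $Q$. Let $\tau$ be an $n$-face of $K_1$, and $v$ a vector in its relative interior. The ray $\R_+v$ lies in a finite neighborhood of $P$, so $v$ belongs to the recession cone of some face $P'\subset P$. That cone is a subcomplex of the Weyl fan, so it contains $\tau$. Thus $y+\tau\subset P$ for any $y\in P'$. The sets $\iota(y+\tau)$, one for each $\tau$, are the required isometric sectors.
\end{proof}

In particular, for given $n$ and $L$ there are only finitely many rough isometry types of Morse quasiflats, over all injective spaces. We also get the pattern of incidences.

\begin{corollary}
Let $Q_1,\dots,Q_k$ be Morse $n$-quasiflats in $X$. For all large $r$, the set $\bigcap_iN_r(Q_i)$ is at finite Hausdorff distance from a finite union of faces of the sectors of $Q_1$.
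\end{corollary}

\begin{proof}
By Hoffman's bound, a point near every $K_i$ is near the subcomplex $\bigcap_iK_i$ of the Weyl fan. Now use assertions 1 and 3 of Theorem \ref{injprecise}.
\end{proof}

\section{Davis complexes}

From now on $W$ is a finitely generated Coxeter group, and $\Si$ is its Davis complex with the Moussong $\cat(0)$ metric. In this section we prove Theorem \ref{coxmain}. The role of the injective hull is played by a union of products of rays and Euclidean spaces.

\subsection{Walls and factors}
We refer to \cite{davis} for the basic facts. A \emph{wall} is the fixed set of a reflection. It bounds two convex half-spaces and contains no vertex. The number of walls separating two points is comparable to their distance, up to an additive constant, and a ball of given radius meets boundedly many walls. Two walls meet if each of the four intersections of their half-spaces contains a vertex.

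A parabolic subgroup $P$ is the stabilizer of a convex subcomplex $\Si_P$, which is a copy of its own Davis complex. The different choices of $\Si_P$ are parallel, and we identify them. The walls crossing $\Si_P$ are the \emph{$P$-walls}, those whose reflections lie in $P$. Each vertex of $\Si$ has a projection to a vertex of $\Si_P$, which lies on the same side of every $P$-wall. We call $P$ \emph{affine} if it is irreducible affine of rank at least $3$; the infinite dihedral group does not count. In that case $\Si_P$ is a Euclidean space of dimension at least $2$, and the proper parabolic subgroups of $P$ are finite.

Intersections of parabolic subgroups are parabolic, and monotone sequences of them stabilize. For a set $\mathcal U$ of walls, $\Pc(\mathcal U)$ is the smallest parabolic subgroup containing their reflections. We need the following facts, which are Lemmas 2.6, 2.1, 2.2 and 2.13, and 2.8 of \cite{cm}.

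\begin{enumerate}
\item[(W1)] The walls have a finite coloring in which distinct walls of the same color are disjoint.
\item[(W2)] If all irreducible components of a parabolic subgroup $P$ are infinite, then its centralizer $P^\perp$ is parabolic, and its normalizer is the parabolic subgroup $P\times P^\perp$. Consequently, pairwise commuting infinite irreducible parabolic subgroups $P_i$ give a convex subcomplex $\prod\Si_{P_i}\subset\Si$.
\item[(W3)] If $\mathcal U$ is a nested sequence of at least two walls, then $\Pc(\mathcal U)$ is infinite and irreducible. Any wall lying between two members of $\mathcal U$ is a $\Pc(\mathcal U)$-wall.
\item[(W4)] (Grid Lemma.) There is $N_0$ with the following property. Let $\mathcal U,\mathcal V$ be finite nested sequences, each of more than $2N_0+1$ walls, such that every wall of $\mathcal U$ meets every wall of $\mathcal V$. Let $\mathcal U'$ be $\mathcal U$ without its first and last $N_0$ walls. Then either $\Pc(\mathcal U)=\Pc(\mathcal V)$ is affine, or $\Pc(\mathcal U')$ commutes with $\Pc(\mathcal V)$.
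\end{enumerate}

A ray that crosses a wall moves away from it at a linear rate. So asymptotic rays cross the same walls, with finitely many exceptions. For an ideal point $\xi$, let $P(\xi)$ be the smallest parabolic subgroup $P$ such that all but finitely many of the walls crossed by a ray to $\xi$ are $P$-walls.

\begin{definition}
A \emph{factor} $v$ consists of an infinite irreducible parabolic subgroup $P_v$ and a convex set $E_v\subset\Si_{P_v}$ of one of two kinds. Either $P_v$ is affine and $E_v=\Si_{P_v}$, or $P_v$ is not affine and $E_v$ is a ray $\ga_v$ whose endpoint $\xi_v$ satisfies $P(\xi_v)=P_v$. Factors with the same ideal boundary are identified. Two factors \emph{commute} if their parabolic subgroups do.
\end{definition}

Give each $E_v$ an origin and orthonormal coordinates. For a set $\si$ of pairwise commuting factors, put $P_\si=\prod_{v\in\si}P_v$ and $E_\si=\prod_{v\in\si}E_v$. By (W2) there is an isometric embedding $h_\si:E_\si\to\Si_{P_\si}$. Sending $y$ to the class of the ray $t\mapsto h_\si(ty)$ gives an isometric embedding $e$ of $E_\si$ in the Tits cone $C_T\Si$. These embeddings are compatible with passing to subsets of $\si$.

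For a finite set $V$ of factors, let
$$T=\bigcup_\si E_\si\subset\prod_{v\in V}E_v\subset\R^N,$$
where $\si$ ranges over the pairwise commuting subsets of $V$. This is a subcomplex of the arrangement of coordinate hyperplanes, and $e:T\to C_T\Si$ is Lipschitz. For $x\in\Si$ and $\eta\in C_T\Si$, let $\exp_x(\eta)$ be the point at time $1$ on the constant speed ray from $x$ representing $\eta$. It is $1$-Lipschitz in each variable. Fix a vertex $o$ and put $h=\exp_o\circ\,e:T\to\Si$. On $E_\si$ this map is at bounded distance from $h_\si$.

\begin{theorem}\label{coxprecise}
Let $Q\subset\Si$ be a Morse $n$-quasiflat. There is a finite set $V$ of factors such that $h:T\to\Si$ is a quasi-isometric embedding, and $Q$ is at finite Hausdorff distance from $h(K)$, where $K\subset T$ is a union of $n$-dimensional coordinate orthants.
\end{theorem}

This implies Theorem \ref{coxmain}. Indeed, move each orthant of $K$ far into its own interior and apply the appropriate $h_\si$. The resulting flat orthants are disjoint, because $h$ is a quasi-isometric embedding.

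For the proof, let $f$ parametrize $Q$. We may assume that $Q$ consists of vertices and contains $o$. The letters $c,C$ denote positive constants which may depend on $Q$ and may change from line to line.

\subsection{Chains of walls}
For a wall $H$, let $H^+$ be the closed half-space not containing $o$. A \emph{chain} is an infinite sequence $a=(a_1,a_2,\dots)$ of walls with $a_1^+\supsetneq a_2^+\supsetneq\cdots$.

\begin{lemma}\label{chains}
There is a finite set of chains with these properties. Each of their walls separates $o$ from a point of $Q$. For every $x\in Q$, all but at most $C$ of the walls separating $o$ from $x$ belong to these chains.
\end{lemma}

\begin{proof}
As in the proof of Theorem \ref{injprecise}, for large $R$ choose a set $Z_R\subset Q$, of size independent of $R$, within $R/(16L)$ of every point of $f(B(0,R))$. Let $\W_R$ be the set of walls separating $o$ from a point of $Z_R$. The walls of one color that separate $o$ from one point of $Z_R$ are nested. So $\W_R$ is a union of a fixed number of nested families.

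Let $Y_R$ be the intersection of the closed half-spaces that contain $o$ and whose walls are not in $\W_R$. It is convex and contains $Z_R$. By Proposition \ref{trap}, each $x\in f(B(0,R/2))$ lies within a distance $D$ of $Y_R$, with $D$ independent of $R$. A wall outside $\W_R$ that separates $o$ from $x$ therefore meets the $D$-ball about $x$, and there are at most $C$ such walls.

Take the ultralimit of each nested family as $R\to\infty$; it consists of the walls that belong to the family for almost every $R$. Each limit is finite or is a chain. Discard the finite ones and increase $C$.
\end{proof}

From now on ``chain'' refers to one of these. Two chains $a,b$ are \emph{compatible} if $a_i^+\cap b_j^+$ contains a vertex for all $i,j$. They are \emph{equivalent} if each $a_i^+$ contains some $b_j^+$, and conversely. After deleting initial segments and increasing $C$, we may assume two things:
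\begin{itemize}
\item the group $P_a=\Pc(a)$ is the parabolic closure of every tail of $a$;
\item if $a_1^+\cap b_1^+$ contains a vertex, then $a$ and $b$ are compatible.
\end{itemize}
By (W3), $P_a$ is infinite and irreducible, equivalent chains have the same group, and
\begin{equation}\label{tail}
P_a\subset P\quad\text{whenever infinitely many walls of $a$ are $P$-walls.}
\end{equation}
Say that $a$ and $b$ have the same \emph{type} if they are equivalent, or if $P_a=P_b$ is affine. Let $V$ be the set of types. For $v\in V$, let $P_v$ be the common group of the chains of type $v$.

\begin{lemma}\label{commute}
If $a$ and $b$ are compatible and of different types, then $P_a$ commutes with $P_b$.
\end{lemma}

\begin{proof}
The chains are not equivalent, so by symmetry we may assume that for all large $i$, the half-space $a_i^+$ contains no $b_j^+$. Fix such an $i$. For large $j$ we also have $a_i^+\not\subset b_j^+$, because $\bigcap_jb_j^+$ is empty. The two half-spaces share a vertex, and their complements share $o$. So $a_i$ meets $b_j$ for all large $j$.

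Choose a long segment $\mathcal U$ of $a$, far out, with $\Pc(\mathcal U')=P_a$. Then choose a long segment $\mathcal V$ of $b$ with $\Pc(\mathcal V)=P_b$, so far out that all its walls meet all walls of $\mathcal U$. Now apply (W4).
\end{proof}

Let $\W_v$ be the set of all $P_v$-walls if $P_v$ is affine, and the set of walls in chains of type $v$ otherwise. Then
\begin{equation}\label{finiteint}
\W_v\cap\W_w\ \text{ is finite for }v\neq w.
\end{equation}
Indeed, distinct affine parabolic subgroups have finite intersection. By (\ref{tail}), a chain with infinitely many walls in an affine $P_v$ has type $v$. Finally, chains sharing infinitely many walls are equivalent.

Let $p_v$ be the projection to $\Si_{P_v}$. If $P_v$ is affine, we regard $v$ as a factor with origin $p_v(o)$. The next lemma makes the other types into factors.

\begin{lemma}\label{ray}
If $P_v$ is not affine, there is a ray $\ga_v\subset\Si_{P_v}$ from $p_v(o)$ which crosses every wall of $\W_v$ and only finitely many other walls.
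\end{lemma}

\begin{proof}
Take a chain $a$ of type $v$ and points $x_i\in Q\cap a_i^+$. A subsequence of the segments from $p_v(o)$ to $p_v(x_i)$ converges to a ray $\ga_v$. Each wall crossed by $\ga_v$ is a $P_v$-wall which separates $o$ from $x_i$ for all large $i$ in the subsequence. So at most $C$ of these walls lie outside the chains.

Suppose $\ga_v$ crosses infinitely many walls of a chain $b$. Then $b$ is compatible with $a$, and $P_b\subset P_v$ by (\ref{tail}). As $P_b$ is nonabelian, it does not commute with $P_v$. By Lemma \ref{commute}, $b$ is equivalent to $a$. There is at least one such $b$, since $\ga_v$ crosses infinitely many walls. Hence $\ga_v$ crosses every wall of every chain equivalent to $a$.
\end{proof}

\subsection{The polyhedral model}
Let $T$ and $h$ be associated with this set $V$ of factors, and put $Y=h(T)$. Define a coarsely Lipschitz map $\theta:\Si\to\prod_vE_v$ as follows. If $P_v$ is affine, $\theta_v(x)$ is the image under $p_v$ of a vertex nearest to $x$. Otherwise $\theta_v(x)\in[0,\infty)$ is the number of walls of $\W_v$ separating $o$ from $x$.

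\begin{lemma}\label{qie}
The map $h$ is a quasi-isometric embedding, and $Y$ is a $\la$-retract for some $\la$.
\end{lemma}

\begin{proof}
Let $y\in E_\si$. Suppose first that $v\notin\si$. By Lemma \ref{ray} and (\ref{finiteint}), only finitely many walls of $\W_v$ cross $h_\si(E_\si)$, so $\theta_v(h(y))$ is bounded. Suppose next that $v\in\si$. The side of a $P_v$-wall on which $h_\si(y)$ lies is determined by $y_v$. So, up to bounded error, $\theta_v(h(y))$ is $y_v$ in the affine case and $\theta_v(\ga_v(y_v))$ otherwise.

By Lemma \ref{ray}, $\theta_v\ga_v$ is a quasi-isometry of $[0,\infty)$. Thus $\theta h$ is at bounded distance from the restriction to $T$ of a product of quasi-isometries. Since $h$ is Lipschitz and $\theta$ is coarsely Lipschitz, $h$ is a quasi-isometric embedding.

The set $T$ is a Lipschitz retract of $\R^N$. To see this, take a Lipschitz retraction $\rho$ of a neighborhood of $T\cap S(0,1)$ in the unit sphere onto that set, and a Lipschitz cutoff $\chi$ supported in the neighborhood and equal to $1$ on the set. Then use $y\mapsto|y|\,\chi(y/|y|)\,\rho(y/|y|)$. Now extend a coarse inverse of $h$ to a coarsely Lipschitz map $\Si\to\R^N$, and compose it with this retraction and with $h$.
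\end{proof}

\begin{lemma}\label{sublinear}
We have $d(f(u),Y)=o(|u|)$ as $|u|\to\infty$.
\end{lemma}

\begin{proof}
For $x\in Q$, let $\si(x)$ be the set of types of the chains $a$ with $x\in a_1^+$. These chains are pairwise compatible, so the types commute by Lemma \ref{commute}. Let $\Theta(x)\in E_{\si(x)}\subset T$ be obtained from $\theta(x)$ by setting the other coordinates to zero. By Lemma \ref{chains} and (\ref{finiteint}), $\Theta$ is at bounded distance from $\theta|_Q$. So it is coarsely Lipschitz, and
$$|\Theta(x)|\geq c\,d(o,x)-C.$$

For $t\geq0$ put $G(x,t)=\exp_x(e(t\Theta(x)))$. We claim that
\begin{equation}\label{far}
d(o,G(x,t))\geq c\,d(o,x)-C.
\end{equation}
If $x$ is far from $o$, Lemma \ref{chains} gives a chain $a$ with $x\in a_i^+$ and $i\geq c\,d(o,x)-C$. Let $v$ be its type. The ray $t\mapsto t\Theta_v(x)$ in $E_v$ eventually lies in $a_i^+$. In the affine case this is because $a_i$ is a hyperplane separating the origin from $\Theta_v(x)$; in the other case it follows from Lemma \ref{ray}. So the ray $t\mapsto h_{\si(x)}(t\Theta(x))$ eventually lies in $a_i^+$. The ray $G(x,\cdot)$ is asymptotic to it and starts in the convex set $a_i^+$, so it stays in $a_i^+$. The walls $a_1,\dots,a_{i-1}$ separate $o$ from $a_i^+$, which proves (\ref{far}).

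We also have
$$d\bigl(G(x,t),h(t\Theta(x))\bigr)\leq d(o,x),\qquad d\bigl(o,h(t\Theta(x))\bigr)=t|\Theta(x)|.$$
So for a large fixed $t_0$, the geodesic from $G(x,t_0)$ to $h(t_0\Theta(x))$ stays at distance at least $d(o,x)-C$ from $o$.

Now pass to any limit $f_\om$ of $f$ with $u_k=0$. The maps $G$ and $\Theta$ have continuous limits. They show that for every $R$, the sphere $f_\om|_{S(0,R)}$ is homotopic, outside the ball of radius $cR$ about $o$, to a map which factors through $h_\om:T\to Y_\om$. The cone $T$ is contractible. If a point $q$ of $f_\om(\R^n)$ were not in $Y_\om$, then for large $R$ this sphere would be null-homotopic in the complement of $q$. That contradicts the Morse condition. So $f_\om(\R^n)\subset Y_\om$ for every such limit, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coxprecise}]
By Lemmas \ref{qie} and \ref{sublinear}, Proposition \ref{trap} applies to $Y$ for all large $R$. Hence $Q\subset N_D(Y)$ for some $D$, and $f$ is at bounded distance from $hF$ for some quasiflat $F:\R^n\to T$. By Proposition \ref{skeleton}, the image of $F$ lies near the $n$-skeleton of the coordinate arrangement. By Proposition \ref{fill}, it is at finite Hausdorff distance from a union $K$ of $n$-dimensional coordinate orthants. These lie in a finite neighborhood of the subcomplex $T$, and hence in $T$.
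\end{proof}

\section{Quasi-isometries of Coxeter groups}\label{secflats}

We prove Theorem \ref{coxflats} in two steps. The number of orthants in a Morse quasiflat is a quasi-isometry invariant, and a Morse $n$-quasiflat with $2^n$ orthants is close to a flat.

Fix $n$, and fix an asymptotic cone $\Si_\om$ with constant base point $o$. The Tits cone embeds isometrically in $\Si_\om$. For a Morse $n$-quasiflat $Q$, with $K$ as in Theorem \ref{coxprecise}, the map $e$ is a homeomorphism from $K$ onto the limit $Q_\om\cong\R^n$. We call the sets $e(E_\si)$ \emph{blocks}, and denote them simply by $E_\si$.

\subsection{Blocks}
Suppose that a nonzero point of a block has nonzero components exactly in the factors $v\in\tau$, and let $\xi$ be its direction. Then $P(\xi)=P_\tau$. So the point determines the groups $P_v$, $v\in\tau$, as the irreducible components of $P(\xi)$. It therefore determines its own components, and the factors in $\tau$. It follows that for any two blocks
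\begin{equation}\label{blockint}
E_\si\cap E_{\si'}=E_{\si\cap\si'}.
\end{equation}

\begin{lemma}\label{blocks}
1. Each $(n-1)$-face of $K$ lies in exactly two orthants of $K$, and no orthant of $K$ is a face of a flat $(n+1)$-orthant in $C_T\Si$.

2. $Q_\om$ is a union of $n$-dimensional blocks $E_\si$, and $P_\si^\perp$ is finite for each of them.
\end{lemma}

\begin{proof}
The first part of 1 holds because $K\cong\R^n$. If the second part failed, a small sphere about an interior point of the orthant would bound in the complement of that point, contrary to the Morse condition.

Let $O$ be an orthant of $K$, and let $\si$ be the set of factors in which it has a nonzero coordinate. By 1, $\dim E_\si=n$. Also $P_\si^\perp$ is finite, since otherwise $\Si_{P_\si}\times\Si_{P_\si^\perp}$ would contain the product of $h_\si(O)$ with a ray. Now consider a facet of $O$ obtained by setting one coordinate of an affine factor to zero. It still involves every factor of $\si$. So the second orthant of $K$ containing this facet lies in $E_\si$, and is the mirror image of $O$. Repeating this gives $E_\si\subset K$.
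\end{proof}

Let $E_\si$ be an $n$-dimensional block of $Q_\om$, and let $v\in\si$ be a ray factor. Put $G_v=P_{\si\sm\{v\}}^\perp$, a parabolic subgroup containing $P_v$. Call $v$ \emph{rigid} in $\si$ if $P_v$ is infinite dihedral and of finite index in $G_v$. In that case $\Si_{G_v}$ has only two ideal points. So the facet $E_{\si\sm\{v\}}$ lies in only two $n$-dimensional blocks, corresponding to the two ends of the line $\Si_{P_v}$.

\begin{lemma}\label{orbit}
If $v$ is not rigid, then the orbit $G_v\xi_v$ has at least three points.
\end{lemma}

\begin{proof}
Suppose it has at most two. An infinite irreducible Coxeter group that is neither affine nor dihedral contains two rank one elements with no common ideal fixed point \cite[\S4]{cf}, so it has no finite orbit at infinity. Hence $P_v$ is infinite dihedral, and the orbit consists of the two ends of $\Si_{P_v}$. Since $P(g\xi_v)=gP_vg^{-1}$, the group $G_v$ normalizes $P_v$. By (W2), $G_v=P_v\times P_\si^\perp$, and $P_\si^\perp$ is finite. So $v$ is rigid.
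\end{proof}

\begin{lemma}\label{double}
For each ray factor $v\in\si$ choose $g_v\in G_v$ with $g_v\xi_v\neq\xi_v$, so that $g_v\in P_v$ for all but at most one $v$. Then there is a Morse quasiflat whose limit in $\Si_\om$ is the union of the blocks obtained from $E_\si$ by replacing some of the $\xi_v$ with $g_v\xi_v$.
\end{lemma}

Such elements exist: one may take for $g_v$ the reflection in a wall crossed by $\ga_v$.

\begin{proof}
Two rays from one point to $\xi_v$ and $g_v\xi_v$ form a quasigeodesic. Take it in $\Si_{P_v}$, or in $\Si_{G_v}$ for the exceptional factor. By (W2), the product of these quasigeodesics with the affine factors of $\si$ is a quasiflat $Q'$ in $\Si$. It is a finite union of orthants, each at finite Hausdorff distance from a translate of an orthant of $Q$.

Consider any limit of $Q'$, now with arbitrary base points. The points that avoid the limits of the boundaries of the orthants are dense in it. Near such a point it coincides with a limit of a translate of $Q$, so the local homology class there has infinite order. On the other hand, the set of points where the local class has finite order is open, because singular chains have compact support. So this set is empty.
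\end{proof}

\subsection{Counting orthants}
Let $\mathcal L$ be the family of finite intersections of the sets $Q_\om$, where $Q$ ranges over the Morse $n$-quasiflats. An \emph{atom} is a minimal element among the $n$-dimensional members of $\mathcal L$.

\begin{lemma}\label{atoms}
Each $Q_\om$ is a finite union of atoms, any two of which meet in dimension less than $n$. Each atom $M$ is isometric to $\R^{n-m}\times[0,\infty)^m$. Here $m$ is the number of maximal elements among the $(n-1)$-dimensional sets $M\cap M'$, with $M'$ an atom.
\end{lemma}

\begin{proof}
For an $n$-dimensional block $E_\si$ of some $Q_\om$, let $M_\si$ be obtained by replacing each rigid ray $\ga_v$ with the line $\Si_{P_v}$. It is isometric to $\R^{n-m}\times[0,\infty)^m$, where $m$ is the number of nonrigid ray factors. Reversing a rigid ray changes none of the groups involved, so all the $n$-dimensional blocks of $M_\si$ give the same set $M_\si$.

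If the limit of a Morse quasiflat contains $E_\si$, then by Lemma \ref{blocks} it contains a second block along each facet $E_{\si\sm\{v\}}$. For rigid $v$ there is only one candidate. So the limit contains $M_\si$.

Next, $M_\si\in\mathcal L$. Apply Lemma \ref{double} once with all $g_v\in P_v$. For each nonrigid $v$, apply it again with $g_v$ replaced by an element sending $\xi_v$ outside $\{\xi_v,g_v\xi_v\}$; this is possible by Lemma \ref{orbit}. By (\ref{blockint}), the limits of these quasiflats intersect in $M_\si$. Every $n$-dimensional member of $\mathcal L$ contains an $n$-dimensional block, again by (\ref{blockint}). So the atoms are exactly the sets $M_\si$, and the first two assertions follow.

Suppose that $M\cap M'$ has dimension $n-1$. It contains a facet $E_{\si\sm\{v\}}$ of some block of $M$. The ray $v$ is not rigid, since otherwise $M$ and $M'$ would share an $n$-dimensional block. As $M\cap M'$ is convex, it lies in the boundary facet of $M$ on which the $v$-coordinate vanishes. Conversely, if $v$ is not rigid and $g\in G_v$ moves $\xi_v$, then $M\cap gM$ is that whole facet. So the maximal elements in question are the $m$ facets of $M$.
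\end{proof}

A quasi-isometry $\Si\to\Si'$ induces a homeomorphism $\Si_\om\to\Si'_\om$ which matches the families $\mathcal L$. By Lemma \ref{atoms} it sends atoms to atoms and preserves $m$. An atom consists of $2^{n-m}$ orthants. Therefore \emph{the number of orthants in a Morse quasiflat is invariant under quasi-isometries}.

\begin{lemma}\label{octa}
If $K$ has exactly $2^n$ orthants, then $Q$ is at finite Hausdorff distance from a flat.
\end{lemma}

\begin{proof}
We begin with a standard argument about flag complexes; compare \cite{mes}. Let $\Lambda$ be the link of the origin in $K$. It is a simplicial mod $2$ cycle of dimension $n-1$, whose vertices are signed coordinate vectors. Call two such vectors \emph{adjacent} if they span a quadrant in $T$. Pairwise adjacent vectors span an orthant in $T$.

Fix a top simplex $\{b_1,\dots,b_n\}$ of $\Lambda$. By Lemma \ref{blocks}, each other vertex $u$ fails to be adjacent to some $b_{i(u)}$. Sending $b_i$ to the $i$th basis vector of $\R^n$, and $u$ to minus the $i(u)$th, defines a simplicial map $\psi$ from $\Lambda$ to the boundary of the cross-polytope. Only one simplex maps onto the positive facet, so $\psi$ has degree $1$ mod $2$.

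As $\Lambda$ has $2^n$ top simplices, $\psi$ is a bijection on top simplices. So neighbors across a codimension one face go to neighbors across its image. The facets of the cross-polytope at a given vertex are connected through codimension one faces at that vertex, so each vertex has just one preimage. Thus $\psi$ is an isomorphism, and the vertices of $\Lambda$ form $n$ nonadjacent pairs $\{b_i,u_i\}$, with all other pairs adjacent.

If one of $b_i,u_i$ lies in an affine factor, then $u_i=-b_i$ by Lemma \ref{blocks}. Otherwise $b_i$ and $u_i$ are ray factors that do not commute, and the parabolic closure $R_i$ of their two groups is infinite and irreducible. Centralizers of infinite irreducible parabolic subgroups are parabolic, so the $R_i$ commute with one another and with the affine factors. Hence $Q$ is at finite Hausdorff distance from the product of the affine factors with quasigeodesics $c_i\subset\Si_{R_i}$, each made of two rays.

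In any limit, the local homology class of this product is the cross product of the local classes of its factors. So each $c_i$ is Morse in $\Si_{R_i}$. It follows that $c_i([-R,R])$ lies within $o(R)$ of the geodesic joining its endpoints. Indeed, in a limit, every interior point of this arc separates the endpoints. By Proposition \ref{trap}, $c_i([-R/2,R/2])$ lies within a fixed distance of that geodesic. Letting $R\to\infty$, we find a line at finite Hausdorff distance from $c_i$. The product of these lines with the affine factors is the required flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coxflats}]
Let $F\subset\Si$ be a Morse $n$-flat and $\varphi:\Si\to\Si'$ a quasi-isometry. The limit $F_\om$ is isometric to Euclidean space and is tiled by orthants with a common vertex. Comparing volumes, there are $2^n$ of them. So the Morse quasiflat $\varphi(F)$ also has $2^n$ orthants. By Lemma \ref{octa} it is at finite Hausdorff distance from a flat $F'$.

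Now let $F$ range over a uniformly Morse family, and $\varphi$ over the $(L,A)$-quasi-isometries. The quasiflats $\varphi(F)$ form a uniformly Morse family. As $F'$ is convex, Proposition \ref{trap} gives $\varphi(F)\subset N_D(F')$ with $D$ uniform. The projection of $\varphi(F)$ to $F'\cong\R^n$ is then a quasiflat with uniform constants. By Proposition \ref{fill}, applied with $N=n$ and the empty arrangement, it is uniformly dense in $F'$. Finally, the flats of maximal dimension form a uniformly Morse family by Lemma \ref{toprank}.
\end{proof}

\end{document}
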